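\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{a4wide}
\usepackage[utf8]{inputenc}
\usepackage{amsfonts,amssymb,amsmath}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{construction}[theorem]{Construction}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\CP}{\C P^2}
\newcommand{\CPb}{\overline{\C P}{}^2}
\newcommand{\sm}{\setminus}
\newcommand{\ks}{\operatorname{ks}}
\newcommand{\aug}{\operatorname{aug}}
\newcommand{\sn}{\operatorname{sn}}
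\newcommand{\id}{\operatorname{id}}

\title{Embedding discs and slicing knots after blowing up}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the disc embedding theorem, surgery and the $s$-cobordism theorem hold for topological $4$-manifolds with arbitrary fundamental group after blowing up, that is, after connected sum with copies of $\CPb$ alone. We deduce a necessary and sufficient condition, in terms of unitary representations, for a stable slice surface with any group to destabilise into a blow-up. As an application, for many divisibilities that are not prime powers, Rokhlin's inequality is the only obstruction to representing a homology class by a locally flat sphere in a blow-up.
\end{abstract}

\maketitle

\section{Introduction}

Let $N$ be a simply-connected $4$-manifold with boundary $S^3$ and let $G$ be a group. A locally flat surface $F\subset N$ is a \emph{$G$-surface} if $\pi_1(N\sm F)\cong G$, and a basic problem is to decide which knots bound $G$-discs. For $G=\Z$ this was solved by Freedman in $D^4$~\cite{FQ} and by Conway, Piccirillo and Powell in general~\cite{CPP}. For $G=\Z_d$, Conway, Orson and Pencovitch~\cite{COP} solved it for knots whose $d$-fold branched cover is a homology sphere, building on the work of Lee and Wilczy\'nski on closed surfaces~\cite{LW90,LW93,LW97}; see~\cite{Pen} for positive genus.

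The method of~\cite{LW90,COP} is to construct the surface in $N\#^r(S^2\times S^2)$ and then to remove the extra summands. The second step needs an algebraic splitting theorem over $\Z[G]$, and it needs Freedman's disc embedding theorem in a manifold with fundamental group $G$. The latter holds when $G$ is \emph{good}, for instance finite, solvable or of subexponential growth~\cite{FQ,FT,KQ}. The same hypothesis appears in $4$-dimensional surgery and in the $s$-cobordism theorem. According to the recent preprint~\cite{OAIdisc} it cannot be dropped: the disc embedding theorem is false in general, and no group containing a nonabelian free group is good.

In this article we show that both restrictions on $G$ disappear if one is allowed to blow up. We write
\[
M(k):=M\#^k\,\CPb
\]
and call these manifolds the \emph{blow-ups} of $M$. Only one orientation of the projective plane is allowed, so $b_2^+$ does not change.

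\subsection{Disc embedding for arbitrary fundamental groups}

Write $\lambda$ for the equivariant intersection pairing. Our main result is the following.

\begin{theorem}\label{thm:Main}
Let $M$ be a compact, oriented, topological $4$-manifold with arbitrary fundamental group.
\begin{enumerate}
\item\label{item:DET} \emph{(Disc embedding.)} Let $f_1,\dots,f_n$ be generically immersed discs whose boundaries form a link in $\partial M$. Let $g_1,\dots,g_n\in\pi_2(M)$ satisfy $\lambda(f_i,g_j)=\delta_{ij}$ and $\lambda(g_i,g_j)=0$ for all $i,j$. Then in some blow-up of $M$, the circles $\partial f_i$ bound disjoint locally flat discs that induce the same framings as the $f_i$.
\item\label{item:SET} \emph{(Sphere embedding.)} Let $f_1,\dots,f_n,g_1,\dots,g_n\in\pi_2(M)$ satisfy $\lambda(f_i,f_j)=0$ for $i\neq j$, $\lambda(f_i,f_i)\in\Z$, $\lambda(f_i,g_j)=\delta_{ij}$ and $w_2(g_i)=0$. Then in some blow-up of $M$, the $f_i$ are represented by disjoint locally flat spheres.
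\item\label{item:scob} \emph{($s$-cobordism.)} If $M$ and $M'$ are $s$-cobordant rel.\ boundary, then $M(k)$ and $M'(k)$ are homeomorphic rel.\ boundary for some $k$.
\item\label{item:surgery} \emph{(Surgery.)} Let $\varphi\colon(M,\partial M)\to(X,\partial X)$ be a degree one normal map to a finite Poincar\'e pair. Suppose that $\varphi$ is a homotopy equivalence on the boundary and has trivial obstruction in $L_4^h(\Z[\pi_1(X)])$. Then for some $k$ there is a $4$-manifold $M'$ with $\partial M'=\partial M$ and a homotopy equivalence $M'\to X\#^k\,\CPb$ extending $\varphi|_{\partial M}$.
\end{enumerate}
In \eqref{item:DET} and \eqref{item:SET}, the embeddings have geometrically dual spheres homotopic to the $g_i$.
\end{theorem}

By~\cite{OAIdisc}, the blow-ups in~\eqref{item:DET} are necessary in general. The number that we use depends on the input, and we give no uniform bound for it. Reversing orientations gives the same theorem with $\CP$ in place of $\CPb$.

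\begin{remark}
The closest earlier results are the stable surgery theorem of Cappell and Shaneson~\cite{CS} and the stable $s$-cobordism theorem of Quinn~\cite{Quinn}. These hold for all groups after adding copies of $S^2\times S^2$. The $\CP$-stable classification~\cite{Kreck,KPT} allows both $\CP$ and $\CPb$, and therefore also allows $S^2\times S^2$. Those theories work equally well in the smooth category, and they erase signature bounds on the genus of a surface. Blowing up is a much weaker operation, and Theorem~\ref{thm:Main} is false smoothly. For example, the positive Whitehead double of the right-handed trefoil has Alexander polynomial one, yet it bounds no smooth nullhomologous disc in any $D^4(k)$~\cite{Hedden,OS}; compare Corollary~\ref{cor:Links}.
\end{remark}

We record two consequences. A link is a \emph{good boundary link} if its group maps onto a free group, with perfect kernel, so that a set of meridians maps to a basis. Untwisted Whitehead doubles of links with vanishing linking numbers are examples. Slicing these links in $D^4$ is the classical test problem for surgery with free groups, and positive results have required further hypotheses; see~\cite{CKP}. For sliceness in definite manifolds in the smooth category, see~\cite{CHH,CT}.

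\begin{corollary}\label{cor:Links}
For $k$ large, a good boundary link bounds disjoint nullhomologous locally flat discs in $D^4\#^k\,\CPb$ whose complement has free fundamental group. The same holds in $D^4\#^k\,\CP$.
\end{corollary}
\begin{proof}
The zero surgery on the link bounds a $4$-manifold $W$ such that $\pi_1(W)$ is free on meridians and $\pi_2(W)$ is a free module with hyperbolic intersection form~\cite[Sections~11.6 and~12.2]{FQ}. Embed a basis of a lagrangian in some $W(k)$ using Theorem~\ref{thm:Main}\eqref{item:SET}, and surger these spheres. Because of the geometric duals, the fundamental group does not change. The integral intersection form becomes $\langle-1\rangle^{\oplus k}$.

Attach $2$-handles along the meridians. This gives a simply-connected manifold with boundary $S^3$ and the same intersection form, in which the cocores are nullhomologous slice discs. If its Kirby-Siebenmann invariant is nonzero, add a copy of $*\CPb$. By Freedman's classification~\cite{Freedman,FQ}, the result is a blow-up of $D^4$. For the last sentence, apply this to the mirror image.
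\end{proof}

The preprint~\cite{OAIBorel} constructs closed aspherical $4$-manifolds with word-hyperbolic fundamental group that are homotopy equivalent but not homeomorphic. On the other hand, we have the following.

\begin{corollary}
Let $M$ and $M'$ be closed, oriented, aspherical $4$-manifolds with word-hyperbolic fundamental group. If they are orientation-preservingly homotopy equivalent, then $M(k)$ and $M'(k)$ are homeomorphic for some $k$.
\end{corollary}
\begin{proof}
For $G=\pi_1(M)$, the Whitehead group vanishes and the $L$-theory assembly map is an isomorphism~\cite{BL}. Hence the surgery obstruction map $\mathcal N(M)\to L_4(\Z[G])$ is injective and $\mathcal N(M\times I,\partial)\to L_5(\Z[G])$ is surjective. So the homotopy equivalence is normally bordant to the identity by a bordism with trivial obstruction. Five-dimensional surgery turns this bordism into an $s$-cobordism, and Theorem~\ref{thm:Main}\eqref{item:scob} applies.
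\end{proof}

\subsection{Slice surfaces with arbitrary group}

Blowing up also simplifies the algebraic half of the destabilisation problem. What remains is a positivity condition.

\begin{definition}\label{def:Positive}
A hermitian $r\times r$ matrix $A$ over $\R[G]$ is \emph{positive} if $\langle\rho(A)\xi,\xi\rangle>0$ for every unitary representation $\rho$ of $G$ on a Hilbert space $V$ and every nonzero $\xi\in V^r$. A \emph{positive $r$-frame} in a $4$-manifold $W$ is a tuple $v_1,\dots,v_r\in\pi_2(W)\otimes\R$ whose Gram matrix $(\lambda(v_i,v_j))$ is positive.
\end{definition}

\begin{theorem}\label{thm:Splitting}
A compact oriented $4$-manifold $W$ has a blow-up of the form $W'\#^r\,\CP$ if and only if $W$ has a positive $r$-frame.
\end{theorem}

Nothing is assumed here about $\pi_1(W)$. The module $\pi_2(W)$ need not be projective, and $\lambda$ may be singular.

One blow-up turns $N\#^r(S^2\times S^2)$ into $N(r+1)\#^r\,\CP$. Up to blowing up, destabilising a slice surface therefore means moving it off some $\CP$ summands. The next theorem says exactly when this is possible. We write $X_F$ for the exterior of a surface $F$.

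\begin{theorem}\label{thm:Slicing}
Let $N$ be a compact, oriented, simply-connected $4$-manifold with boundary $S^3$, let $x\in H_2(N,\partial N)$, and let $G$ be any group. Let $F\subset N\#^r\,\CP$ be a $G$-surface with boundary a knot $K$, representing $x\oplus0$. The following are equivalent:
\begin{itemize}
\item For some $k$, there is a homeomorphism of $N(k)\#^r\,\CP$ that fixes the boundary, induces the identity on $H_2$, and moves $F$ off the $r$ projective lines.
\item
\begin{enumerate}
\item\label{item:spherical} Each of the $r$ projective lines is homologous to a map of a sphere into $X_F$, and
\item\label{item:positive} $X_F$ has a positive $r$-frame.
\end{enumerate}
\end{itemize}
When these hold, $K$ bounds a $G$-surface in $N(k)$ that has the genus of $F$ and represents $x\oplus0$.
\end{theorem}

The case $N=D^4$, $x=0$ is included. By Hopf's exact sequence, condition~\eqref{item:spherical} is automatic when $H_2(G)=0$.

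\begin{example}
Let $F$ be a $\Z_d$-disc and suppose that the $d$-fold branched cover of $K$ is a homology sphere. Condition~\eqref{item:positive} says that each eigenspace of $\pi_2(X_F)\otimes\C$ has a positive definite subspace of dimension $r$. By the calculations in~\cite[Section~3.4]{COP}, this reads
\[
b_2(N)\geq-\Big(\sigma(N)-\frac{2j(d-j)}{d^2}\,x\cdot x+\sigma_K(e^{2\pi ij/d})\Big)\qquad\text{for }0<j<d.
\]
This is the half of the signature inequality of~\cite[Theorem~1.1]{COP} that is unaffected by blowing up. Thus~\eqref{item:positive} is the form taken by that inequality for a general group.
\end{example}

\subsection{Rokhlin's inequality}

We apply these results to a question in which no group is prescribed. Let $X$ be closed and simply-connected, and let $x\in H_2(X)$ have divisibility $d$ and $x\cdot x>0$. If $x$ is represented by a locally flat sphere and $m$ is an odd prime power dividing $d$, then
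\begin{equation}\label{eq:Rokhlin}
b_2^+(X)\geq\frac{m^2-1}{4m^2}\,x\cdot x.
\end{equation}
This is due to Rokhlin~\cite{Rokhlin} and Hsiang and Szczarba~\cite{HS}; see~\cite{LW90} and~\cite[Section~3.4]{COP} for the locally flat setting. Lee and Wilczy\'nski's theorem~\cite{LW93} decides whether $x$ is represented by a sphere when $d$ is even or a prime power. For other $d$, their spheres require the stronger inequality obtained by putting $m=d$ in~\eqref{eq:Rokhlin}. After blowing up, we close this gap whenever $d$ has a prime power factor larger than $\sqrt d$. This covers every odd $d$ with exactly two prime divisors.

\begin{theorem}\label{thm:Rokhlin}
Let $X$ be a closed, oriented, simply-connected $4$-manifold and let $x\in H_2(X)$ satisfy $x\cdot x>0$. Suppose that $x$ has divisibility $d=\ell m$, where $1<\ell<m$ are odd and coprime and $m$ is a prime power. Then $x\oplus0$ is represented by a locally flat sphere in some blow-up of $X$ if and only if~\eqref{eq:Rokhlin} holds.
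\end{theorem}

The groups that we use are amalgamated products of hyperbolic triangle groups. They contain nonabelian free groups, so Theorem~\ref{thm:Main} is essential to the argument. We do not know whether Theorem~\ref{thm:Rokhlin} extends to the remaining odd $d$.

\begin{example}
The class $15[\C P^1]$ is represented by a sphere in a blow-up of $\CP\#^t(S^2\times S^2)$ if and only if $t\geq53$. For a sphere with abelian group, the condition is $t\geq55$. In the notation of~\cite[Definition~1.11]{COP}, with $N$ a punctured $\CP(k)$ for $k$ large and $x=15[\C P^1]$, the unknot therefore has $\sn_{x,N}=53$ and $\sn^{\operatorname{simple}}_{x,N}=55$; compare~\cite[Remark~1.14]{COP}.
\end{example}

\subsection*{Organisation}

Section~\ref{sec:Whitney} establishes the Whitney trick after blowing up, and Section~\ref{sec:ProofMain} deduces Theorem~\ref{thm:Main}. Section~\ref{sec:Positivity} converts positive frames into orthonormal ones. Theorems~\ref{thm:Splitting} and~\ref{thm:Slicing} are proved in Section~\ref{sec:Destabilising}, and Theorem~\ref{thm:Rokhlin} in Section~\ref{sec:Rokhlin}.

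\subsection*{Conventions}

All $4$-manifolds are topological, compact, connected and oriented, and embeddings are locally flat. Surfaces with boundary are properly mapped, except for Whitney discs. We use topological transversality, normal bundles and generic immersions as in~\cite{FQ,PRT}. The form $\lambda$ satisfies $\lambda(au,bv)=a\lambda(u,v)\overline b$. A generically immersed sphere $f$ with self-intersection number $\mu(f)$ and normal Euler number $e(f)$ satisfies
\begin{equation}\label{eq:mu}
\lambda(f,f)=\mu(f)+\overline{\mu(f)}+e(f).
\end{equation}
In particular, if $\lambda(f,f)\in\Z$ then $f$ is homotopic to a generic immersion with $\mu=0$. The preprints~\cite{OAIdisc,OAIBorel} are cited for context and are not used in any proof.

\section{The Whitney trick after blowing up}\label{sec:Whitney}

This section contains the main geometric argument, which we first outline. It is classical that a blow-up removes a double point from a surface; see e.g.~\cite{KM}. So immersed Whitney discs can be made disjoint and embedded by blowing up. However, this lowers their framings, and further blow-ups can only lower them more. For this reason we do not use the resulting discs for Whitney moves. We use them, together with discs of the same kind that cap off the Clifford tori, only to kill fundamental groups, and for that purpose framings are irrelevant. Each Whitney circle then lies on the boundary of its own simply-connected submanifold, in which the Clifford torus provides a dual class. Inside this submanifold, Freedman's simply-connected theorem produces a correctly framed disc.

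\subsection{Blow-ups and Freedman's theorem}

Let $p$ be an interior point of a generically immersed surface in $M$. Choose an orientation-preserving chart $\C^2$ centred at $p$ in which the one or two sheets through $p$ are coordinate axes. We ignore the orientations of the sheets, so this is possible at double points of either sign. Blow up the origin of the chart. The proper transform is a generic immersion of the same surface in $M(1)$. If $p$ was a double point, then it has been removed. The normal Euler number of each component, relative to a given framing on its boundary, drops by one for each of its sheets through $p$.

Blowing up does not change $G=\pi_1(M)$, and there is an orthogonal decomposition
\begin{equation}\label{eq:pi2}
\pi_2(M(k))=\pi_2(M)\oplus\Z[G]\langle E_1,\dots,E_k\rangle,\qquad\lambda(E_i,E_j)=-\delta_{ij}.
\end{equation}

We use the following case of the disc embedding theorem; see~\cite[Theorem~A]{PRT}.

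\begin{theorem}[Freedman]\label{thm:Freedman}
Let $U$ be a simply-connected $4$-manifold and let $D$ be a generically immersed disc in $U$. Suppose that $s\in H_2(U)$ satisfies $s\cdot s=0$ and $D\cdot s=1$. Then $\partial D$ bounds an embedded disc in $U$ that induces the same framing as $D$. This disc has a framed, generically immersed, geometrically dual sphere representing $s$.
\end{theorem}

\subsection{Simply-connected neighbourhoods}

\begin{proposition}\label{prop:Key}
Let $Y$ be a $4$-manifold and let $D_1,\dots,D_n$ be generically immersed discs whose boundaries $\gamma_1,\dots,\gamma_n$ form a link in $\partial Y$. Let $T_1,\dots,T_n\subset\partial Y$ be disjoint tori such that
\begin{enumerate}
\item $T_i$ meets $\gamma_i$ transversely in one point and misses $\gamma_j$ for $j\neq i$;
\item the map $\pi_1(T_i)\to\pi_1(Y)$ is trivial.
\end{enumerate}
Then some blow-up of $Y$ contains pairwise disjoint, simply-connected, codimension zero submanifolds $U_i\supset\gamma_i\cup T_i$ with the following property. The circle $\gamma_i$ bounds an embedded disc in $U_i$ that induces the same framing as $D_i$, and this disc has a framed geometrically dual sphere in $U_i$ that is homologous in $U_i$ to $T_i$.
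\end{proposition}

\begin{proof}
Choose disjoint bicollars $T_i\times[-2,2]\subset\partial Y$, each meeting the link in a single arc $\{p_i\}\times[-2,2]$. Let $V_i\subset\partial Y$ be the union of the $i$-th bicollar with a thin tubular neighbourhood of $\gamma_i$. The $V_i$ are pairwise disjoint and $V_i\simeq T_i\vee\gamma_i$. Choose simple closed curves $\alpha_i\subset T_i\times\{-1\}$ and $\beta_i\subset T_i\times\{1\}$ that miss $\gamma_i$ and represent a basis of $\pi_1(T_i)$. Then $\alpha_i,\beta_i,\gamma_i$ normally generate $\pi_1(V_i)$.

By the second hypothesis, the $\alpha_i$ and $\beta_i$ bound discs in $Y$. Choose these discs so that, together with the $D_i$, they form a generic immersion of $3n$ discs. Blow up every double point of this immersion. The proper transforms are $3n$ disjoint embedded discs. Let $D_i'$ be the one bounded by $\gamma_i$. The framings of $\gamma_i$ induced by $D_i$ and $D_i'$ differ by an integer. If this integer is odd, blow up one further point of $D_i'$, so that it becomes even. Call the resulting manifold $Y(k)$.

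Choose a collar $\partial Y\times[0,1]\subset Y(k)$ in which the $3n$ discs are products. Let $U_i$ be the union of $V_i\times[0,1]$ with thin tubular neighbourhoods of the discs bounded by $\alpha_i$, $\beta_i$ and $\gamma_i$. The $U_i$ are pairwise disjoint. Each is obtained from $V_i\times[0,1]$ by attaching $2$-handles along $\alpha_i,\beta_i,\gamma_i$, so it is simply-connected.

The class $s=[T_i]\in H_2(U_i)$ has $s\cdot s=0$ because $T_i\subset\partial U_i$. The parallel torus $T_i\times\{\frac12\}$ in the collar meets $D_i'$ transversely in one point, so $D_i'\cdot s=1$ for a suitable orientation of $T_i$. A local kink changes the framing induced by a disc by $\pm2$, and both signs occur. Adding local kinks to $D_i'$ therefore gives an immersed disc in $U_i$ that induces the same framing as $D_i$ and still has intersection number $1$ with $s$. Now apply Theorem~\ref{thm:Freedman} in $U_i$.
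\end{proof}

\begin{remark}
The configuration used above, a torus with two wrongly framed caps and a dual disc, is a relative version of Gompf's nucleus of an elliptic surface~\cite{Gompf}. Nuclei split off $S^2\times S^2$ topologically but in general not smoothly, which is why the argument is confined to the topological category. The use of Clifford tori as duals to Whitney discs, in the next proof, is standard~\cite{FQ,PRT}.
\end{remark}

\subsection{Embedded Whitney discs}

\begin{theorem}\label{thm:Whitney}
Let $f\colon S\looparrowright M$ be a generic immersion of a compact, possibly disconnected surface, such that $\pi_1(M\sm f(S))\to\pi_1(M)$ is an isomorphism. Let $W_1,\dots,W_n$ be framed, generically immersed Whitney discs for $f$, with disjointly embedded boundaries and with interiors disjoint from $f(S)$.

Then, after blowing up finitely many points of $M\sm f(S)$, the Whitney circles $\partial W_i$ bound disjoint, embedded, framed Whitney discs $\overline W_i$ with interiors disjoint from $f(S)$. The $\overline W_i$ have framed geometrically dual spheres that are disjoint from $f(S)$ and nullhomotopic in the blow-up of $M$.
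\end{theorem}

\begin{proof}
Let $Y$ be the exterior of a thin regular neighbourhood of $f(S)$. Then $D_i:=W_i\cap Y$ is obtained from $W_i$ by removing an embedded boundary collar, and the circles $\gamma_i=\partial D_i$ form a link in $\partial Y$.

Pick one of the two double points paired by $W_i$. Near this point, choose coordinates $(z,w)\in\C^2$ in which
\[
f(S)=\{zw=0\},\qquad Y=\{|z|\geq1,\ |w|\geq1\},\qquad W_i=\R_{\geq0}\times\R_{\geq0}.
\]
The Clifford torus $T_i=\{|z|=|w|=1\}$ lies in $\partial Y$. It meets $\gamma_i$ transversely at $(1,1)$ and nowhere else, and it misses the other $\gamma_j$. As $T_i$ lies in a ball in $M$ and $\pi_1(Y)\cong\pi_1(M)$, the map $\pi_1(T_i)\to\pi_1(Y)$ is trivial.

Apply Proposition~\ref{prop:Key}, and let $\overline W_i$ be the union of the resulting embedded disc with the collar $W_i\sm D_i$. The new disc induces the same framing on $\gamma_i$ as $D_i$, so $\overline W_i$ is a framed Whitney disc. Its dual sphere lies in the interior of $U_i$, so it misses $f(S)$ and the other Whitney discs. Finally, consider the union of $U_i$ with the solid torus $\{|z|=1,\ |w|\leq1\}$ bounded by $T_i$. This space is simply-connected and the dual sphere is nullhomologous in it. The sphere is therefore nullhomotopic.
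\end{proof}

\begin{remark}
We have only used that $\CPb$ is simply-connected and contains two embedded spheres meeting transversely in one point. Given any closed $4$-manifold with these properties, a connected sum at the intersection point resolves a double point. If both spheres have even square, then the parities of the framings never change. Otherwise they can be corrected by a connected sum with a sphere of odd square. So Theorem~\ref{thm:Whitney}, and with it Theorem~\ref{thm:Main}, also holds with, for example, the $E_8$-manifold in place of $\CPb$.
\end{remark}

\section{Proof of the main theorem}\label{sec:ProofMain}

The reductions of the four statements of Theorem~\ref{thm:Main} to the Whitney trick are the usual ones, and they make no assumption on the fundamental group. We go through them in order to check that the blow-ups do no harm.

\begin{lemma}\label{lem:Cancel}
Let $f_1,\dots,f_n$ be generically immersed discs or spheres in $M$, with framed geometrically dual spheres $g_1,\dots,g_n$. Suppose that some of the double points of $\bigcup f_i$ are arranged in algebraically cancelling pairs over $\Z[\pi_1(M)]$. Then, after blowing up points away from the $f_i$, these pairs can be removed by Whitney moves that create no new double points. The resulting surfaces have geometrically dual spheres homotopic to the $g_i$.
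\end{lemma}
\begin{proof}
The pairs admit framed, generically immersed Whitney discs with disjointly embedded boundaries~\cite[Chapter~1]{FQ}. Tube the interiors of these discs into parallel copies of the $g_i$ to make them disjoint from the $f_i$. They stay framed because the $g_i$ are framed. The geometric duals also show that removing $\bigcup f_i$ does not change the fundamental group. Hence Theorem~\ref{thm:Whitney} provides disjoint embedded Whitney discs $\overline W_j$ in a blow-up.

By general position, we can assume that the $g_i$ miss the blown-up points and the Whitney circles. Remove the intersections of the $g_i$ with the $\overline W_j$ by tubing the $g_i$ into parallel copies of the spheres dual to the $\overline W_j$. These spheres are nullhomotopic and miss the $f_i$. So the $g_i$ keep their homotopy classes and stay geometrically dual to the $f_i$. Now perform the Whitney moves.
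\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Main}]
We begin with~\eqref{item:SET}. Represent the $f_i$ by generic immersions with $\mu(f_i)=0$, and the $g_i$ by framed generic immersions. The geometric Casson lemma~\cite[Section~1.5]{FQ},~\cite{PRT} makes two algebraically dual families geometrically dual by regular homotopies. These homotopies preserve $\lambda$ and $\mu$, so all double points of $\bigcup f_i$ then occur in algebraically cancelling pairs. Lemma~\ref{lem:Cancel} removes them.

For~\eqref{item:DET}, use~\eqref{eq:mu} to represent the $g_i$ by framed generic immersions with $\mu(g_i)=0$. Choose $\mu_i\in\Z[\pi_1(M)]$ representing $\mu(f_i)$. By tubing into parallel copies of the $g_j$, replace $f_i$ with
\[
f_i-\mu_ig_i-\sum_{j>i}\lambda(f_i,f_j)g_j.
\]
The new discs have the same framed boundaries and are still algebraically dual to the $g_j$. Their intersection and self-intersection numbers vanish. Conclude as in the previous paragraph, noting that regular homotopies preserve the boundary framings.

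For~\eqref{item:scob}, we recall the part of the proof of the $s$-cobordism theorem that precedes the use of the disc embedding theorem; see~\cite[Section~7.1]{FQ} or~\cite[Chapter~20]{DETBook}. The $s$-cobordism has a handle decomposition with only $2$- and $3$-handles. Its middle level $M_{1/2}$ contains two families $\{A_i\}$ and $\{B_i\}$, each consisting of disjoint framed embedded spheres, with the following properties. Surgery on the $B_i$ gives $M$, surgery on the $A_i$ gives $M'$, we have $\lambda(A_i,B_j)=\delta_{ij}$, and the combined family $\{A_i\}\cup\{B_i\}$ has framed geometrically dual spheres.

Apply Lemma~\ref{lem:Cancel} to the combined family. The blow-ups take place away from these spheres, so the two surgeries on $M_{1/2}(k)$ give $M(k)$ and $M'(k)$. The Whitney moves amount to an isotopy of the family $\{A_i\}$. After this isotopy, $A_i$ meets $B_i$ in one point and misses $B_j$ for $j\neq i$. A neighbourhood of $A_i\cup B_i$ is now a punctured $S^2\times S^2$, and both surgeries replace it with a ball. Thus $M(k)\cong M'(k)$ rel.\ boundary.

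For~\eqref{item:surgery}, perform surgeries on circles so that $\varphi$ is $2$-connected and its kernel $K_2\subset\pi_2(M)$ has a hyperbolic basis $f_1,g_1,\dots,f_n,g_n$. This is possible because the obstruction vanishes~\cite[Chapter~5]{WallBook}. Connected sums with $X$ are formed in a top cell~\cite[Theorem~2.4]{WallPoincare}. As $\varphi$ has degree one and is surjective on $\pi_1$, we may assume that it is a homeomorphism over a ball in this cell. The degree one map $\varphi\#\id\colon M(k)\to X\#^k\,\CPb$ is then $2$-connected with the same kernel $K_2$. By~\eqref{item:SET}, for $k$ large the $f_i$ are represented by disjoint embedded spheres with trivial normal bundles and geometric duals. Surgery on these spheres preserves the fundamental group and kills $K_2$, so it produces a homotopy equivalence.
\end{proof}

\section{The positivity condition}\label{sec:Positivity}

In this section, $W$ is a $4$-manifold with fundamental group $G$. Our aim is to turn a positive frame in $W$ into an orthonormal family in a blow-up of $W$. By~\eqref{eq:pi2}, exceptional classes allow us to subtract any sum of hermitian squares over $\Z[G]$ from a Gram matrix, so the task is to produce such sums.

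\begin{notation}
We view an $r$-tuple $v$ of elements of $\pi_2(W)\otimes\R$ as a column, and write $\lambda(v,w)$ for the matrix $(\lambda(v_i,w_j))$. Then $\lambda(Av,Bw)=A\lambda(v,w)B^*$, where $*$ denotes the conjugate transpose. Scalars stand for scalar matrices. Note that a finite sum $\sum X_iX_i^*$ can be written as $BB^*$ for a single rectangular matrix $B$.
\end{notation}

\subsection{Sums of hermitian squares}

The next lemma is a version of the noncommutative Positivstellensatz; compare~\cite{HM,NT,Ozawa}. We include the standard proof because we need it for matrices with rational coefficients.

\begin{lemma}\label{lem:SOS}
Let $\K$ be $\Q$ or $\R$, and let $A\in M_r(\K[G])$ be positive. Then $A=\epsilon+BB^*$ for some $\epsilon>0$ in $\K$ and some rectangular matrix $B$ over $\K[G]$.
\end{lemma}
\begin{proof}
Let $\mathcal H$ be the $\K$-vector space of hermitian matrices in $M_r(\K[G])$, and let $\mathcal C\subset\mathcal H$ consist of the finite sums $\sum X_iX_i^*$. Positive elements of $\K$ are sums of squares, so $\mathcal C$ is a cone. Write $e_{ij}$ for the matrix units. For $u=\pm ge_{ij}$ with $g\in G$, we have
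\[
2-(u+u^*)=(1-u)(1-u)^*+(1-e_{ii})\in\mathcal C.
\]
Every element of $\mathcal H$ is a nonnegative combination of such elements $u+u^*$. Hence
\[
p(H):=\inf\{t\in\K\mid t-H\in\mathcal C\}
\]
is less than $+\infty$ for every $H\in\mathcal H$. Applying the augmentation and the trace shows that $p(H)>-\infty$. The function $p$ is sublinear, and the lemma asserts that $p(-A)<0$.

Suppose instead that $p(-A)\geq0$. The Hahn-Banach theorem gives a $\K$-linear map $\phi\colon\mathcal H\to\R$ with $\phi\leq p$ and $\phi(-A)=p(-A)$. Then $\phi(A)\leq0$, $\phi(1)=1$ and $\phi\geq0$ on $\mathcal C$. Extend $\phi$ to an $\R$-linear functional on $M_r(\R[G])$ that vanishes on skew-hermitian matrices. The symmetric form $(X,Y)\mapsto\phi(Y^*X)$ is positive semidefinite; for $\K=\Q$ this follows by approximating the coefficients of $X$.

Consider the associated real Hilbert space. By left multiplication, $G$ acts on it by isometries and the $e_{ij}$ act as a system of matrix units commuting with $G$. So this space has the form $V^r$ for an orthogonal representation $V$ of $G$. The class $\xi$ of the identity matrix is a unit vector with $\langle A\xi,\xi\rangle=\phi(A)\leq0$. After complexifying, this contradicts the positivity of $A$.
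\end{proof}

\begin{lemma}\label{lem:Integral}
Let $v$ be a positive $r$-frame in $W$.
\begin{enumerate}
\item\label{item:open} In any finite-dimensional space of $r$-tuples containing $v$, all tuples close enough to $v$ are positive frames. In particular, there is a positive $r$-frame in $\pi_2(W)\otimes\Q$.
\item\label{item:scale} If $v$ lies in $\pi_2(W)\otimes\Q$, then there is an integer $c>0$ such that $cv$ comes from $\pi_2(W)$ and $\lambda(cv,cv)=1+BB^*$ with $B$ a matrix over $\Z[G]$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:SOS}, $\lambda(v,v)$ is bounded below by the same $\epsilon>0$ in all unitary representations. A small perturbation of $v$ changes the Gram matrix by a small amount in $\ell^1$-norm, and hence in every operator norm. This proves~\eqref{item:open}. For~\eqref{item:scale}, write $\lambda(v,v)=\epsilon+B_0B_0^*$ over $\Q[G]$ and let $c$ clear all denominators. Then $\lambda(cv,cv)=1+(c^2\epsilon-1)+(cB_0)(cB_0)^*$, and the nonnegative integer $c^2\epsilon-1$ is a sum of squares.
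\end{proof}

\subsection{Prescribing the homology classes}

Lemma~\ref{lem:Integral} is all the algebra needed for Theorem~\ref{thm:Splitting}. For Theorem~\ref{thm:Slicing} we must also lift a given splitting of the integral form, as in the splitting theorem of Lee and Wilczy\'nski~\cite{LW93}. This requires sums of squares inside the augmentation ideal $J\subset\Z[G]$. Following an idea from~\cite{NT,Ozawa}, we control them with a Laplacian. Fix a finite generating set $\Sigma$ of $G$ and put
\[
\Delta=\sum_{s\in\Sigma}(1-s)(1-s^{-1}).
\]
Let $\mathcal C_J$ be the set of finite sums $\sum X_iX_i^*$ with $X_i\in M_r(J)$, and let $\mathcal D$ be the additive group that it generates. Note that $\Delta\in\mathcal C_J$, and that $XY^*+YX^*\in\mathcal D$ for all $X,Y\in M_r(J)$.

\begin{lemma}\label{lem:Laplacian}
If $D\in\mathcal D$, then $D+L\Delta\in\mathcal C_J$ for all large integers $L$.
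\end{lemma}
\begin{proof}
It suffices to treat $D=-XX^*$ with $X\in M_r(J)$. The set of $X$ for which the conclusion holds is an additive group, because
\[
(X+Y)(X+Y)^*+(X-Y)(X-Y)^*=2XX^*+2YY^*.
\]
It contains $X=(1-s)ge_{ij}$ for $s\in\Sigma$ and $g\in G$, since in that case $XX^*=(1-s)(1-s^{-1})e_{ii}$. These matrices generate $M_r(J)$ additively.
\end{proof}

\begin{proposition}\label{prop:Orthonormal}
Suppose that $W$ has a positive $r$-frame. Then for some $k$ there are $e_1,\dots,e_r\in\pi_2(W(k))$ with $\lambda(e_i,e_j)=\delta_{ij}$. If $u_1,\dots,u_r\in\pi_2(W)$ have integral intersection numbers $u_i\cdot u_j=\delta_{ij}$, then $e_i$ can be chosen to be homologous to $u_i$.
\end{proposition}
\begin{proof}
Suppose that $w$ is a tuple in $\pi_2(W)$ with $\lambda(w,w)=1+CC^*$, where $C$ is an $r\times k$ matrix over $\Z[G]$. Let $E$ be the column of exceptional classes of $W(k)$. By~\eqref{eq:pi2}, the tuple $e=w+CE$ satisfies $\lambda(e,e)=1$. Together with Lemma~\ref{lem:Integral}, this proves the first assertion. Elements of $J\pi_2(W(k))$ are nullhomologous. For the second assertion, it therefore suffices to find $w$ with
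\begin{equation}\label{eq:Goal}
w\equiv u\mod J\pi_2(W)\qquad\text{and}\qquad\lambda(w,w)-1\in\mathcal C_J.
\end{equation}

First we adjust $u$. The matrix $H=\lambda(u,u)-1$ is hermitian with entries in $J$. By~\eqref{eq:mu}, its diagonal entries have the form $y+\overline y$ with $y\in J$. Hence $H=S+S^*$ for some $S\in M_r(J)$. The Gram matrix of $(1-S)u$ is
\[
(1-S)(1+H)(1-S^*)=1+SS^*-(SH+HS^*)+\big(S^2S^*+S(S^2)^*\big).
\]
After replacing $u$ with $(1-S)u$, we may thus assume that $\lambda(u,u)=1+D$ with $D\in\mathcal D$.

Next we adjust the positive frame. Start with a rational positive frame $v$. For a suitable small $t\in\Q$, the frame $v+tu$ is positive and the rational matrix $\aug\lambda(v+tu,u)=\aug\lambda(v,u)+t$ is invertible. Multiply $v+tu$ on the left by the inverse of this matrix, which preserves positivity, and then apply Lemma~\ref{lem:Integral}\eqref{item:scale}. The result is a tuple in $\pi_2(W)$, again called $v$, such that
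\[
\lambda(v,v)=1+BB^*\qquad\text{and}\qquad\lambda(v,u)=c+Z,
\]
where $B$ is a matrix over $\Z[G]$, $c$ is a positive integer and $Z\in M_r(J)$.

For a positive integer $L$, set $w=u+L\Delta v$. Then
\begin{align*}
\lambda(w,w)-1&=D+L\Delta(c+Z)+L(c+Z^*)\Delta+L^2\Delta(1+BB^*)\Delta\\
&=\big(D-Z^*Z+2Lc\Delta\big)+(L\Delta+Z^*)(L\Delta+Z^*)^*+(L\Delta B)(L\Delta B)^*.
\end{align*}
The last two terms lie in $\mathcal C_J$. By Lemma~\ref{lem:Laplacian}, so does the first when $L$ is large. This establishes~\eqref{eq:Goal}.
\end{proof}

\section{Destabilising}\label{sec:Destabilising}

We now combine the algebra of Section~\ref{sec:Positivity} with the sphere embedding theorem.

\begin{lemma}\label{lem:Lines}
If $e_1,\dots,e_r\in\pi_2(W)$ satisfy $\lambda(e_i,e_j)=\delta_{ij}$, then some blow-up of $W$ decomposes as $W'\#^r\,\CP$, with the projective lines representing the $e_i$.
\end{lemma}
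\begin{proof}
Blow up $r$ times and put $g_i=e_i+E_i$. Then $\lambda(e_i,g_j)=\delta_{ij}$, and $w_2(g_i)=0$ because $g_i\cdot g_i=0$. By Theorem~\ref{thm:Main}\eqref{item:SET}, the $e_i$ are represented by disjoint embedded spheres in a further blow-up. Each has square $+1$, so its tubular neighbourhood is a punctured $\CP$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Splitting}]
If $W$ has a positive $r$-frame, apply Proposition~\ref{prop:Orthonormal} and Lemma~\ref{lem:Lines}. Conversely, suppose that $W(k)\cong W'\#^r\,\CP$. Use~\eqref{eq:pi2} to write the tuple of projective lines as $v+BE$ with $v$ in $\pi_2(W)$. Then $\lambda(v,v)=1+BB^*$, which is positive.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Slicing}]
Write $h_1,\dots,h_r$ for the homology classes of the projective lines. Suppose first that the homeomorphism exists. The preimages of the lines are disjoint spheres of square $+1$ in $X_F(k)$, and they represent the $h_i$. Write this tuple of spheres as $v+BE$ with $v$ in $\pi_2(X_F)$. As above, $v$ is a positive frame. Since $h_i$ has no exceptional component, $v_i$ represents $h_i$. So conditions~\eqref{item:spherical} and~\eqref{item:positive} hold.

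Conversely, assume these conditions and choose $u_i\in\pi_2(X_F)$ representing $h_i$. Proposition~\ref{prop:Orthonormal} and Lemma~\ref{lem:Lines} give a decomposition $X_F(k)=X'\#^r\,\CP$ whose projective lines are homologous to the $u_i$. Gluing back the neighbourhood of $F$, we obtain
\[
N(k)\#^r\,\CP=N'\#^r\,\CP\qquad\text{with }F\subset N'.
\]
The manifold $N'$ is simply-connected and $\ks(N')=\ks(N)$. Its second homology is the orthogonal complement of the $h_i$, which is $H_2(N(k))$. By Freedman's classification~\cite[Theorem~10.1]{FQ}, this identification is induced by a homeomorphism $N'\to N(k)$ rel.\ boundary. Its connected sum with the identity of $\#^r\CP$ is the required homeomorphism.

The image of $F$ in $N(k)$ has boundary $K$ and represents $x\oplus0$. Its exterior is $X'$, and $\pi_1(X')\cong\pi_1(X_F)\cong G$.
\end{proof}

\section{Spheres realising Rokhlin's inequality}\label{sec:Rokhlin}

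This section proves Theorem~\ref{thm:Rokhlin}. Throughout, $1<\ell<m$ are odd and coprime, $d=\ell m$, and
\[
s_j:=\frac jd-\frac12,\qquad\text{so that}\qquad e^{2\pi ij/d}=-e^{2\pi is_j}\qquad(0\leq j<d).
\]
We start from a stable sphere with group $\Z_d$. Its exterior may lack positive classes at the eigenvalues closest to $-1$. We supply these by taking connected sums with a knotted sphere whose group is $\Z_\ell*\Z_m$. Each such sum raises $b_2^+$ by one but contributes two positive classes at those eigenvalues. The main work is to check positivity in all unitary representations of the new group.

\subsection{The building blocks}

Let $W$ be a $4$-manifold with finite cyclic fundamental group $C$. For a character $\chi$ of $C$, write $b^+(W,\chi)$ for the maximal dimension of a positive definite subspace of the $\chi$-eigenspace of $\pi_2(W)\otimes\C$.

\begin{lemma}\label{lem:Cyclic}
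Let $\Pi_1,\dots,\Pi_n\in\R[C]$ be idempotents. Suppose that for each $\chi$, at most $b^+(W,\chi)$ of them satisfy $\chi(\Pi_i)=1$. Then there are pairwise orthogonal $w_1,\dots,w_n\in\pi_2(W)\otimes\R$ with $\lambda(w_i,w_i)=\Pi_i$.
\end{lemma}
\begin{proof}
The ring $\R[C]$ is a product of copies of $\R$ and $\C$, and the form splits accordingly. In each factor, choose an orthonormal family indexed by those $i$ for which $\Pi_i$ is nonzero in that factor. Let $w_i$ be the sum of the vectors with index $i$.
\end{proof}

The next construction is of the type used by Sato~\cite{Sato} to produce knotted spheres in $S^2\times S^2$.

\begin{construction}\label{cons:Block}
For $p\geq2$, let $Z_p$ be obtained from $S^1\times S^3$ by surgery on a circle representing $p$ times a generator. It has fundamental group $\Z_p$, Euler characteristic $2$ and signature $0$. The deck group acts freely on the universal cover, so by the Lefschetz and $G$-signature theorems each nontrivial eigenspace has dimension $2$ and signature $0$. Hence $b^+(Z_p,\chi)=1$ for $\chi\neq1$.

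The manifold $Z_\ell\#Z_m$ has fundamental group $\langle a,b\mid a^\ell,b^m\rangle$. Let $P$ be the result of surgery on a circle representing $ab$, and let $S_P\subset P$ be the belt sphere. As $\ell$ and $m$ are coprime, $P$ is simply-connected. It is smooth, with Euler characteristic $4$ and signature $0$, so $b_2^+(P)=1$. The sphere $S_P$ has square zero, group $\Z_\ell*\Z_m$ and meridian $ab$. Its exterior has first homology $\Z_d$, so $[S_P]$ has divisibility $d$.

For a group element $g$ of order $p$, set $\Pi_g=1-\frac1p(1+g+\dots+g^{p-1})$. In a unitary representation, $\Pi_g$ is the orthogonal projection whose kernel is the space of $g$-invariant vectors. Apply Lemma~\ref{lem:Cyclic} to $Z_\ell$ and $Z_m$, and move the spheres involved off the surgery circle by general position. This gives $\alpha,\beta\in\pi_2(P\sm S_P)\otimes\R$ with
\[
\lambda(\alpha,\alpha)=\Pi_a,\qquad\lambda(\beta,\beta)=\Pi_b,\qquad\lambda(\alpha,\beta)=0.
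\]
\end{construction}

\subsection{A spectral estimate}

\begin{lemma}\label{lem:Spectral}
Let $a,b$ and $c=ab$ be unitary operators on a Hilbert space with $a^\ell=b^m=c^d=1$. Fix $0<\kappa\leq\frac1{4m^2}$. Let $V_\pm$ be the sum of the $e^{2\pi ij/d}$-eigenspaces of $c$ over those $j$ with $s_j^2\leq\frac1{4m^2}\pm\kappa$. If $\zeta,\eta\in V_+$ satisfy
\[
a\zeta=\zeta,\qquad b\eta=\eta,\qquad\zeta-\eta\in V_-,
\]
then $\zeta=\eta=0$.
\end{lemma}
\begin{proof}
Put $q=\sin^2(\pi/2m)$ and $p=\sin^2(\pi/2\ell)$, so that $0<q<p\leq\frac14$. For $0<y\leq\pi/2$ we have $y^{-2}<\sin^{-2}y<y^{-2}+1$. As $m^2-\ell^2\geq16$, it follows that $1/q-1/p>64/\pi^2-1>2$. Hence
\begin{equation}\label{eq:pq}
q/p\leq1-2q.
\end{equation}
The function $\psi(y)=\sin^2(\pi\sqrt y)$ is increasing and concave on $[0,\frac14]$, and $\psi(\frac1{4m^2})=q$. Define $\delta\in(0,q]$ by $\psi(\frac1{4m^2}-\kappa)=q-\delta$. Concavity gives $\psi(\frac1{4m^2}+\kappa)\leq q+\delta$. The operator $\Theta=\frac14(1+c)^*(1+c)$ acts on the $j$-th eigenspace as $\sin^2(\pi s_j)$. Therefore
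\begin{equation}\label{eq:Upper}
\Theta\leq q-\delta\ \text{ on }V_-\qquad\text{and}\qquad\Theta\leq q+\delta\ \text{ on }V_+.
\end{equation}

Since $m$ is odd, every $m$-th root of unity $z$ satisfies $|1+z|^2\geq4q$. Similarly, every $\ell$-th root of unity satisfies $|1+z|^2\geq4p$. As $c^{-1}\zeta=b^{-1}\zeta$ and $c\eta=a\eta$, we obtain
\begin{equation}\label{eq:Lower}
\langle\Theta\zeta,\zeta\rangle\geq q\|\zeta\|^2\qquad\text{and}\qquad\langle\Theta\eta,\eta\rangle\geq p\|\eta\|^2.
\end{equation}
Write $\zeta=\zeta_0+\nu$ and $\eta=\eta_0+\nu$, where $\zeta_0,\eta_0\in V_-$ and $\nu\in V_+$ is orthogonal to $V_-$. Comparing~\eqref{eq:Upper} with~\eqref{eq:Lower} yields $\|\zeta_0\|\leq\|\nu\|$ and
\[
\|\eta_0\|^2\leq\frac{\delta-(p-q)}{\delta+(p-q)}\|\nu\|^2\leq\frac{2q-p}{p}\|\nu\|^2\leq(1-4q)\|\nu\|^2.
\]
Here the second inequality uses $\delta\leq q$ and the third uses~\eqref{eq:pq}.

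Finally, $\langle(1-c^{-1})\zeta,\eta\rangle=\langle(1-b^{-1})\zeta,\eta\rangle=0$ because $\eta$ is $b$-invariant. Thus
\[
\langle(1-c^{-1})\nu,\nu\rangle=-\langle(1-c^{-1})\zeta_0,\eta_0\rangle.
\]
The real part of $1-c^{-1}$ is $2(1-\Theta)$, which is at least $2(1-2q)$ on $V_+$. It follows that
\[
2(1-2q)\|\nu\|^2\leq2\|\zeta_0\|\,\|\eta_0\|\leq2\sqrt{1-4q}\,\|\nu\|^2.
\]
Since $\sqrt{1-4q}<1-2q$, this forces $\nu=0$, and then $\zeta_0=\eta_0=0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:Rokhlin}}

Blowing up changes neither side of~\eqref{eq:Rokhlin}, so this inequality is necessary. Assume from now on that it holds. Write $n=x\cdot x$ and $b^+=b_2^+(X)$, and note that $b^+\geq2$. For $0<j<d$, consider the integers
\begin{equation}\label{eq:Ij}
I_j:=b^+-\frac{j(d-j)}{d^2}\,n=b^+-\frac n4+ns_j^2\ \geq\ n\Big(s_j^2-\frac1{4m^2}\Big).
\end{equation}
Let $R\geq0$ be the least integer such that $I_j\geq-R$ for all $j$. By~\eqref{eq:Ij} and~\eqref{eq:Rokhlin},
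\begin{equation}\label{eq:R}
R\leq\frac n{4m^2}\leq\frac{b^+}{m^2-1}<b^+.
\end{equation}

\subsubsection*{The stable sphere}
The class $x\oplus0\in H_2(X(1))$ is not characteristic. By~\cite[Theorem~2.1]{LW90}, or by~\cite[Theorem~1.10]{COP} applied to the unknot, it is represented by a sphere $S_0$ with group $\Z_d$ in $X_0=X(1)\#^t(S^2\times S^2)$, for some $t$. We may take $t\geq R$. Let $W_0$ be the exterior of $S_0$, let $c\in\pi_1(W_0)$ be the meridian, and let $\chi_j$ be the character with $\chi_j(c)=e^{2\pi ij/d}$.

For $j\neq0$, the $\chi_j$-eigenspace of $\pi_2(W_0)\otimes\C$ agrees with that of the branched cover. It is nonsingular, of dimension $b_2(X_0)$ and signature $\sigma(X_0)-2j(d-j)n/d^2$; see~\cite{Rokhlin} or~\cite[Section~3.4]{COP}. For $j=0$, the eigenspace is the orthogonal complement of $[S_0]$ in $H_2(X_0;\C)$. Therefore
\begin{equation}\label{eq:Indices}
b^+(W_0,\chi_j)=t+I_j\ \text{ for }j\neq0,\qquad b^+(W_0,\chi_0)=t+b^+-1.
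\end{equation}

Let $(X_1,S_1)$ be the connected sum of the pair $(X_0,S_0)$ with $R$ copies of the pair $(P,S_P)$ from Construction~\ref{cons:Block}. The class $[S_1]$ has square $n$ and divisibility $d$, and $b_2^+(X_1)=b^++t+R$. The exterior $W_1$ of $S_1$ is obtained by gluing the $R+1$ exteriors along solid tori that are neighbourhoods of meridians. Hence
\[
\pi_1(W_1)=\langle c,a_1,b_1,\dots,a_R,b_R\mid c^d=a_i^\ell=b_i^m=1,\ a_ib_i=c\rangle.
\]

\subsubsection*{The positive frame}
We show that $W_1$ has a positive $(t+R)$-frame. For $1\leq i\leq R$, define
\[
\Omega_i=\{0<j<d\mid I_j\leq-i\},\qquad\Omega_i'=\{0<j<d\mid I_j<i\}.
\]
These sets are invariant under $j\mapsto d-j$. So there are idempotents $\Pi_i,\Pi_i'\in\R[\Z_d]$ such that $\chi_j(\Pi_i)=0$ exactly for $j\in\Omega_i$, and $\chi_j(\Pi_i')=0$ exactly for $j\in\Omega_i'$.

Consider the list consisting of these $2R$ idempotents and $t-R$ copies of $1$. For $j\neq0$, the number of entries on which $\chi_j$ takes the value $1$ is
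\[
t-R+\#\{1\leq i\leq R\mid i>-I_j\}+\#\{1\leq i\leq R\mid i\leq I_j\}=t+\min(I_j,R).
\]
For $j=0$ the number is $t+R$. By~\eqref{eq:R} and~\eqref{eq:Indices}, Lemma~\ref{lem:Cyclic} applies. It gives pairwise orthogonal elements of $\pi_2(W_0)\otimes\R$: there are $t-R$ of square $1$, together with $w_i$ and $w_i'$ of squares $\Pi_i$ and $\Pi_i'$.

Let $\alpha_i,\beta_i$ be the classes from the $i$-th copy of Construction~\ref{cons:Block}. Classes from different pieces of $W_1$ are orthogonal. Our frame consists of the $t-R$ elements of square $1$ and the $R$ pairs
\[
\alpha_i+w_i,\qquad\alpha_i+\beta_i+w_i'.
\]
Its Gram matrix is block diagonal, and the block of the $i$-th pair is
\[
\begin{pmatrix}\Pi_{a_i}+\Pi_i&\Pi_{a_i}\\ \Pi_{a_i}&\Pi_{a_i}+\Pi_{b_i}+\Pi_i'\end{pmatrix}.
\]
In a unitary representation $V$ of $\pi_1(W_1)$, the value of this block on $(\xi,\eta)\in V^2$ is
\[
\|\Pi_{a_i}(\xi+\eta)\|^2+\|\Pi_{b_i}\eta\|^2+\|\Pi_i\xi\|^2+\|\Pi_i'\eta\|^2.
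\]
Suppose that this vanishes. Then $\zeta=\xi+\eta$ is $a_i$-invariant and $\eta$ is $b_i$-invariant. Put $\kappa=i/n$, which is at most $\frac1{4m^2}$ by~\eqref{eq:R}. By~\eqref{eq:Ij}, we have $s_j^2\leq\frac1{4m^2}-\kappa$ for $j\in\Omega_i$, and $s_j^2\leq\frac1{4m^2}+\kappa$ for $j\in\Omega_i'$. In the notation of Lemma~\ref{lem:Spectral}, this means that $\xi\in V_-$ and $\eta\in V_+$. That lemma gives $\zeta=\eta=0$, and so $\xi=0$. Hence the frame is positive.

\subsubsection*{Conclusion}
By Theorem~\ref{thm:Splitting}, a blow-up of $W_1$ splits off $t+R$ copies of $\CP$. Remove these summands and glue back the neighbourhood of $S_1$. We obtain a closed simply-connected $4$-manifold $X_2$ with $b_2^+(X_2)=b^+$ and $\ks(X_2)=\ks(X)$. It contains an embedded sphere whose class $x_2$ has square $n$ and divisibility $d$.

Blow up each of $X$ and $X_2$ at least twice, in such a way that their second Betti numbers agree. The two intersection forms are then odd and indefinite with the same rank and signature, so they are isometric. The primitive classes $x/d$ and $x_2/d$ have the same square. Neither is characteristic, as each is orthogonal to an exceptional class. Wall proved that for a unimodular form with $b_2^+,b_2^-\geq2$, the orthogonal group acts transitively on the primitive non-characteristic vectors of a given square~\cite{WallOrthogonal}. So some isometry takes $x_2\oplus0$ to $x\oplus0$. By~\cite[Theorem~10.1]{FQ}, it is induced by a homeomorphism. This homeomorphism carries our sphere to a sphere representing $x\oplus0$ in a blow-up of $X$. \qed

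\begin{thebibliography}{BKK+21}

\bibitem[BKK+21]{DETBook} S.~Behrens, B.~Kalm\'ar, M.~H.~Kim, M.~Powell and A.~Ray (eds.), \emph{The disc embedding theorem}, Oxford University Press, 2021.

\bibitem[BL12]{BL} A.~Bartels and W.~L\"uck, \emph{The Borel conjecture for hyperbolic and CAT(0)-groups}, Ann. of Math. \textbf{175} (2012).

\bibitem[CHH13]{CHH} T.~Cochran, S.~Harvey and P.~Horn, \emph{Filtering smooth concordance classes of topologically slice knots}, Geom. Topol. \textbf{17} (2013).

\bibitem[CKP20]{CKP} J.~C.~Cha, M.~H.~Kim and M.~Powell, \emph{A family of freely slice good boundary links}, Math. Ann. \textbf{376} (2020).

\bibitem[COP25]{COP} A.~Conway, P.~Orson and M.~Pencovitch, \emph{Simply slicing knots}, arXiv:2507.00431.

\bibitem[CPP25]{CPP} A.~Conway, L.~Piccirillo and M.~Powell, \emph{$4$-manifolds with boundary and fundamental group $\Z$}, Comment. Math. Helv. \textbf{100} (2025).

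\bibitem[CS71]{CS} S.~Cappell and J.~Shaneson, \emph{On four dimensional surgery and applications}, Comment. Math. Helv. \textbf{46} (1971).

\bibitem[CT14]{CT} T.~Cochran and E.~Tweedy, \emph{Positive links}, Algebr. Geom. Topol. \textbf{14} (2014).

\bibitem[FQ90]{FQ} M.~Freedman and F.~Quinn, \emph{Topology of $4$-manifolds}, Princeton University Press, 1990.

\bibitem[Fre82]{Freedman} M.~Freedman, \emph{The topology of four-dimensional manifolds}, J. Differential Geom. \textbf{17} (1982).

\bibitem[FT95]{FT} M.~Freedman and P.~Teichner, \emph{$4$-manifold topology I: subexponential groups}, Invent. Math. \textbf{122} (1995).

\bibitem[Gom91]{Gompf} R.~Gompf, \emph{Nuclei of elliptic surfaces}, Topology \textbf{30} (1991).

\bibitem[Hed07]{Hedden} M.~Hedden, \emph{Knot Floer homology of Whitehead doubles}, Geom. Topol. \textbf{11} (2007).

\bibitem[HM04]{HM} J.~W.~Helton and S.~McCullough, \emph{A Positivstellensatz for non-commutative polynomials}, Trans. Amer. Math. Soc. \textbf{356} (2004).

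\bibitem[HS71]{HS} W.-C.~Hsiang and R.~Szczarba, \emph{On embedding surfaces in four-manifolds}, Proc. Sympos. Pure Math. \textbf{22} (1971).

\bibitem[KM61]{KM} M.~Kervaire and J.~Milnor, \emph{On $2$-spheres in $4$-manifolds}, Proc. Nat. Acad. Sci. U.S.A. \textbf{47} (1961).

\bibitem[KPT22]{KPT} D.~Kasprowski, M.~Powell and P.~Teichner, \emph{Four-manifolds up to connected sum with complex projective planes}, Amer. J. Math. \textbf{144} (2022).

\bibitem[KQ00]{KQ} V.~Krushkal and F.~Quinn, \emph{Subexponential groups in $4$-manifold topology}, Geom. Topol. \textbf{4} (2000).

\bibitem[Kre99]{Kreck} M.~Kreck, \emph{Surgery and duality}, Ann. of Math. \textbf{149} (1999).

\bibitem[LW90]{LW90} R.~Lee and D.~Wilczy\'nski, \emph{Locally flat $2$-spheres in simply connected $4$-manifolds}, Comment. Math. Helv. \textbf{65} (1990).

\bibitem[LW93]{LW93} R.~Lee and D.~Wilczy\'nski, \emph{Representing homology classes by locally flat $2$-spheres}, $K$-Theory \textbf{7} (1993).

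\bibitem[LW97]{LW97} R.~Lee and D.~Wilczy\'nski, \emph{Representing homology classes by locally flat surfaces of minimum genus}, Amer. J. Math. \textbf{119} (1997).

\bibitem[NT13]{NT} T.~Netzer and A.~Thom, \emph{Real closed separation theorems and applications to group algebras}, Pacific J. Math. \textbf{263} (2013).

\bibitem[Ope26a]{OAIdisc} OpenAI, \emph{A boundary-only obstruction to four-dimensional disk embedding}, preprint, September 2026, \url{github.com/openai/math}.

\bibitem[Ope26b]{OAIBorel} OpenAI, \emph{Nonhomeomorphic closed aspherical four-manifolds with the same homotopy type}, preprint, October 2026, \url{github.com/openai/math}.

\bibitem[OS03]{OS} P.~Ozsv\'ath and Z.~Szab\'o, \emph{Knot Floer homology and the four-ball genus}, Geom. Topol. \textbf{7} (2003).

\bibitem[Oza16]{Ozawa} N.~Ozawa, \emph{Noncommutative real algebraic geometry of Kazhdan's property (T)}, J. Inst. Math. Jussieu \textbf{15} (2016).

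\bibitem[Pen26]{Pen} M.~Pencovitch, \emph{Simple slice surfaces}, arXiv:2609.22924.

\bibitem[PRT20]{PRT} M.~Powell, A.~Ray and P.~Teichner, \emph{The $4$-dimensional disc embedding theorem and dual spheres}, arXiv:2006.05209.

\bibitem[Qui83]{Quinn} F.~Quinn, \emph{The stable topology of $4$-manifolds}, Topology Appl. \textbf{15} (1983).

\bibitem[Rok71]{Rokhlin} V.~A.~Rokhlin, \emph{Two-dimensional submanifolds of four-dimensional manifolds}, Funct. Anal. Appl. \textbf{5} (1971).

\bibitem[Sat91]{Sato} Y.~Sato, \emph{Locally flat $2$-knots in $S^2\times S^2$ with the same fundamental group}, Trans. Amer. Math. Soc. \textbf{323} (1991).

\bibitem[Wal62]{WallOrthogonal} C.~T.~C.~Wall, \emph{On the orthogonal groups of unimodular quadratic forms}, Math. Ann. \textbf{147} (1962).

\bibitem[Wal67]{WallPoincare} C.~T.~C.~Wall, \emph{Poincar\'e complexes I}, Ann. of Math. \textbf{86} (1967).

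\bibitem[Wal70]{WallBook} C.~T.~C.~Wall, \emph{Surgery on compact manifolds}, Academic Press, 1970.

\end{thebibliography}

\end{document}
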